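\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{theoA}{Theorem}
\newtheorem{corA}[theoA]{Corollary}
\renewcommand{\thetheoA}{\Alph{theoA}}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}

\newcommand{\G}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\K}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\M}{\mathbf M}
\newcommand{\T}{\mathbf T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
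\newcommand{\CQ}{\mathcal Q}
\newcommand{\CO}{\mathcal O}
\newcommand{\irr}{\operatorname{Irr}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ul}{\underline}

\title{\bf A local-global principle for unipotent blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Sp\"ath's Character Triple Conjecture, and hence Dade's Conjecture, for the unipotent $\ell$-blocks of simple, simply connected finite reductive groups of every type. Here $\ell$ is an odd good prime, different from the defining characteristic and not dividing the order of the centre, with $\ell\neq 3$ for ${\bf D}_4(q)$ and ${}^3{\bf D}_4(q)$. The proof covers a larger class of blocks, which includes all blocks, at all odd primes, of ${\rm Sp}_{2n}(2^f)$ and $\Omega^\pm_{2n}(2^f)$ for $n\geq 5$. We also extend Rossi's local-global principle for unipotent characters from types $\bf A$, $\bf B$ and $\bf C$ to all types. The main tool is a uniform extendibility theorem for characters of Levi subgroups.
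\end{abstract}

\tableofcontents

\section{Introduction}

The counting conjectures in the representation theory of finite groups predict that the numerical invariants of an $\ell$-block can be recovered from normalisers of $\ell$-subgroups. Dade's Conjecture \cite{Dad92}, \cite{Dad94} does this for the number of characters of each defect, by means of an alternating sum over chains of $\ell$-subgroups. Sp\"ath \cite{Spa17} reduced its projective form to the validity, for quasi-simple groups, of the \emph{Character Triple Conjecture}. This asks for the cancellation in the sum to be realised by a bijection that respects automorphisms, Clifford theory and blocks. The McKay Conjecture is now a theorem \cite{CS24}, and a proof of the numerical blockwise Alperin Weight Conjecture has been announced \cite{OAI26}, but to our knowledge the conjectures of Dade and Sp\"ath are still open. The latter is known, for instance, for $\ell$-solvable groups \cite{Ros22}, and for cyclic blocks and the groups ${\rm SL}_2(q)$ \cite[Section 9]{Spa17}. In non-defining characteristic, the former is also known for general linear and unitary groups \cite{An01} and for several families of small rank.

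For finite reductive groups, Rossi \cite{Ros24} proposed to replace $\ell$-subgroups by $e$-split Levi subgroups, developing ideas of Brou\'e, Fong and Srinivasan on unipotent blocks. He showed that for most good primes the resulting conjectures imply the original ones \cite{Ros23a}. In \cite{Ros23b} he proved the part of them that concerns unipotent characters, for groups of type $\bf A$, $\bf B$ and $\bf C$. Two obstacles separate that result from the Character Triple Conjecture for unipotent blocks. First, its proof depends on extendibility results that were obtained one type at a time. Second, a unipotent block also contains characters from the Lusztig series of non-trivial $\ell$-elements, and these are not all accounted for. In this paper we remove both obstacles.

Let $\G$ be a simple, simply connected algebraic group in characteristic $p$, with a Frobenius endomorphism $F$ defining an $\mathbb F_q$-structure. Put $G:=\G^F$, $A:=\aut_{\mathbb F}(G)$ and $X:=G\rtimes A$. The group $A$ is described in Section \ref{sec:aut}, and equals $\aut(G)$ when $G$ is quasi-simple. Let $\ell\neq p$ be a prime and let $e$ be the order of $q$ modulo $\ell$ (modulo $4$ if $\ell=2$). We denote by $\Pi$ the set of odd primes, other than $p$, that are good for $\G$ and do not divide $|Z(G)|$, with $3$ removed if $G$ has type ${\bf D}_4(q)$ or ${}^3{\bf D}_4(q)$. Let $\E_\Pi(G)$ be the union of the Lusztig series $\E(G,t)$ for which $t$ is a $\Pi$-element. If $\ell\in\Pi$, this is a union of $\ell$-blocks by the theorem of Brou\'e and Michel \cite[Theorem 9.12]{CE04}, and we call these the \emph{$\Pi$-blocks}. Every unipotent block is a $\Pi$-block.

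A \emph{normal $\ell$-chain} is a chain $\sigma=\{1=P_0<\dots<P_n\}$ of $\ell$-subgroups of $G$, all normal in $P_n$. An \emph{$e$-chain} is a chain $\sigma=\{\G=\bL_0>\dots>\bL_n\}$ of $e$-split Levi subgroups, and we write $\bL(\sigma):=\bL_n$. In both cases $|\sigma|:=n$. Given a block $B$ of $G$ and $d\geq0$, let $\C^d(B)_\pm$ be the set of pairs $(\sigma,\vartheta)$ in which $\sigma$ is a normal $\ell$-chain with $(-1)^{|\sigma|}=\pm1$, and $\vartheta$ is an irreducible character of the stabiliser $G_\sigma$ with defect $d$ and $\bl(\vartheta)^G=B$. For $\ell\in\Pi$, define $\CL^d(B)_\pm$ in the same way using $e$-chains. We write $\sim_G$ for $G$-block isomorphism of character triples.

\begin{theoA}\label{thm:A}
Let $\ell\in\Pi$, let $B$ be a $\Pi$-block of $G$ with non-trivial defect groups, and let $d\geq 0$. There is an $A_B$-equivariant bijection
\[\Lambda:\C^d(B)_+/G\to\C^d(B)_-/G\]
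such that
\[(X_{\sigma,\vartheta},G_\sigma,\vartheta)\sim_G(X_{\rho,\chi},G_\rho,\chi)\]
whenever $\Lambda$ sends the orbit of $(\sigma,\vartheta)$ to that of $(\rho,\chi)$. The same is true with $\CL^d(B)_\pm$ in place of $\C^d(B)_\pm$.
\end{theoA}

The first assertion is the Character Triple Conjecture \cite[Conjecture 6.3]{Spa17} for $B$ with respect to $G\unlhd X$. Comparing cardinalities gives Dade's Conjecture for $B$, namely
\[\sum_\sigma(-1)^{|\sigma|}\,\bigl|\{\vartheta\in\irr(G_\sigma)\mid d(\vartheta)=d,\ \bl(\vartheta)^G=B\}\bigr|=0,\]
where $\sigma$ runs over the normal $\ell$-chains up to $G$-conjugacy. When $p=2$ all semisimple elements have odd order, so for many classical groups every block is a $\Pi$-block.

\begin{corA}\label{cor:B}
Let $q$ be a power of $2$ and let $G$ be one of the groups ${\rm Sp}_{2n}(q)$, $\Omega^+_{2n}(q)$ with $n\geq5$, $\Omega^-_{2n}(q)$ with $n\geq 4$, ${\rm SL}_n(q)$ with $\gcd(n,q-1)=1$, or ${\rm SU}_n(q)$ with $\gcd(n,q+1)=1$. Then the Character Triple Conjecture with respect to $G\unlhd X$, and Dade's Conjecture, hold for every odd prime $\ell$ and every $\ell$-block of $G$ of positive defect.
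\end{corA}

The same construction extends the main results of \cite{Ros23b}. That paper considers a subset $\CL^d_{\rm u}(B)_\pm$ of $\CL^d(B)_\pm$, attached to unipotent characters and their twists by linear characters, which we recall in Section \ref{sec:echains}. Next, for a unipotent $e$-cuspidal pair $(\bL,\lambda)$ and an $e$-chain $\sigma$, let $k^d(\sigma;\bL,\lambda)$ be the number of irreducible characters of $G_\sigma$ of defect $d$ that lie above a member of the series $\E(\bL(\sigma)^F,(\M,\mu))$, for some $G$-conjugate $(\M,\mu)$ of $(\bL,\lambda)$ with $\M\leq\bL(\sigma)$.

\begin{theoA}\label{thm:C}
Let $\G$ be of any type and let $d\geq0$.
\begin{enumerate}
\item If $\ell\in\Pi$, then for every block $B$ of $G$ the conclusion of Theorem \ref{thm:A} holds for the sets $\CL^d_{\rm u}(B)_\pm$.
\item Let $\ell\neq p$ be any prime and $(\bL,\lambda)$ a unipotent $e$-cuspidal pair with $\bL\neq\G$. The number of characters of defect $d$ in $\E(G,(\bL,\lambda))$ is
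\[\sum_\sigma(-1)^{|\sigma|+1}k^d(\sigma;\bL,\lambda),\]
where $\sigma$ runs over the $e$-chains of positive length up to $G$-conjugacy.
\end{enumerate}
\end{theoA}

In types $\bf A$, $\bf B$ and $\bf C$, part (i) is exactly \cite[Theorem A]{Ros23b}. Part (ii) is a version of \cite[Theorem B]{Ros23b} for a single series, without twists, which allows $\ell=2$ and bad primes. See \cite{RS24} for a related alternating sum for spetses.

Both theorems rest on a parametrisation of $e$-Harish-Chandra series of the kind conjectured in \cite[Parametrisation B]{Ros24}. The cuspidal pairs $(\M,\mu)$ in the next statement are the $e$-Jordan-cuspidal pairs with $\mu\in\E_\Pi(\M^F)$; see Definition \ref{def:cusp} and Section \ref{sec:sc}. They include all unipotent $e$-cuspidal pairs.

\begin{theoA}\label{thm:D}
For every cuspidal pair $(\M,\mu)$ there is a defect preserving $A_{\M,\mu}$-equivariant bijection
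\[\Omega:\E(G,(\M,\mu))\to\irr(N_G(\M)\mid\mu)\]
such that $\chi$ and $\Omega(\chi)$ extend to their stabilisers in $X$ and $X_\M$ respectively. If $\ell\in\Pi$, then
\[(X_\chi,G,\chi)\sim_G(X_{\M,\Omega(\chi)},N_G(\M),\Omega(\chi)).\]
\end{theoA}

The main new ingredient is Theorem \ref{thm:ext}. It says that in the adjoint group every character in $\E_\Pi$ of a Levi subgroup extends to its stabiliser in the full group of automorphisms. For unipotent characters this comes from a theorem of Malle \cite{Mal08}, by an argument that already appears in \cite[Section 2.A]{Spa23}. We carry these extensions through Lusztig induction. The difficulty is that the normaliser of a Levi subgroup seldom stabilises a parabolic subgroup, but the stabiliser of a $\Pi$-element does so after a restriction of scalars. Restriction of scalars was used in a similar way by Digne \cite{Dig99} and Ruhstorfer \cite{Ruh22a}, and parabolic subgroups stable under a graph automorphism were exploited in \cite{Ruh22c}. The pairing of chains that we then use is Rossi's.

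Our method does not give Theorem \ref{thm:A} for primes outside $\Pi$, nor for blocks whose semisimple label has order divisible by such a prime.

\subsection{Structure of the paper}

Section \ref{sec:back} contains a criterion for block isomorphisms of character triples and the results on finite reductive groups that we quote. The extendibility results are proved in Section \ref{sec:ext} and applied to $e$-Harish-Chandra series in Section \ref{sec:par}. In Section \ref{sec:final} we lift the parametrisation to chain stabilisers, deduce Theorems \ref{thm:C} and \ref{thm:D}, and pass from $e$-chains to $\ell$-chains to obtain Theorem \ref{thm:A}.

\section{Notation and background material}\label{sec:back}

\subsection{Characters and blocks of finite groups}\label{sec:triples}

We follow \cite{Isa76} and \cite{Nav98}. Subscripts denote stabilisers, and the defect of $\chi\in\irr(N)$ is given by $\ell^{d(\chi)}=|N|_\ell/\chi(1)_\ell$. Let $\CO$ be the localisation of the ring of algebraic integers at a maximal ideal containing $\ell$, and let $k$ be its residue field. A bar denotes reduction to $k$. If $z$ is an element of a group algebra and $S$ is a subset of the group, then $z|_S$ is the part of $z$ supported on $S$.

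Let $N\unlhd Y$ be finite groups and let $(H_i,M_i,\vartheta_i)$, for $i=1,2$, be character triples with $Y=NH_i$ and $M_i=N\cap H_i$. By \cite[Definition 3.6 and Remark 3.7]{Spa17}, they are \emph{$N$-block isomorphic} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item Some defect group $D_i$ of $\bl(\vartheta_i)$ satisfies $C_Y(D_i)\leq H_i$.
\item There are projective representations $\CP_i$ of $H_i$ associated with $\vartheta_i$ that have the same factor set $\alpha$ on $Y/N\simeq H_i/M_i$ and take the same scalar values on $C_Y(N)$.
\item If $N\leq J\leq Y$ and $\CQ$ is an irreducible projective representation of $J/N$ with factor set $\alpha^{-1}$, then the characters $\psi_i$ of $J\cap H_i$ afforded by $\CQ\otimes\CP_i$ satisfy $\bl(\psi_1)^J=\bl(\psi_2)^J$.
\end{enumerate}
This relation is symmetric and transitive, and it is unaffected if one triple is replaced by an $N$-conjugate \cite[Lemma 3.8]{Spa17}. A triple satisfying (a) is related to itself.

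Suppose now that (b) holds with $\alpha$ taking its values in roots of unity, so that the $\CP_i$ may be realised over $\CO$. Suppose also that
\begin{equation}\label{eq:Z}
\text{there are $\ell$-subgroups $Z_i\leq M_i$ with $Z_i\unlhd H_i$ and $C_Y(Z_i)\leq H_i$.}
\end{equation}
Then (a) holds, and the induced blocks in (c) are defined \cite[Theorems 4.8 and 4.14]{Nav98}. For a coset $c\in Y/N$, let $(kc)^N$ be the span of the $N$-class sums contained in $c$. By Schur's lemma, applied to these class sums, $\overline{\CP}_i(z|_{H_i})$ is a scalar $\omega_i(z)$ for each $z\in(kc)^N$. The element $z|_{H_i}-z|_{C_Y(Z_i)}$ is a combination of sums of non-trivial $Z_i$-orbits. Hence it lies in the nilpotent ideal $J(kZ_i)kH_i$, and the scalar by which it acts is zero. Since the Brauer homomorphism is multiplicative, we obtain
\begin{equation}\label{eq:omega}
\overline{\CP}_i\bigl(z|_{C_Y(Z_i)}\bigr)=\omega_i(z)\cdot 1
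\qquad\text{and}\qquad
\omega_i(z)\omega_i(z')=\overline{\alpha}(c,c')\,\omega_i(zz')
\end{equation}
for $z\in(kc)^N$ and $z'\in(kc')^N$. The next lemma is a variant of \cite[Lemma 3.2]{CS15} and of its refinement in \cite[Section 1]{Ruh22b}.

\begin{lem}\label{lem:block}
In this situation, let $NC_Y(N)\leq Y_0\unlhd Y$, and suppose that $Y/Y_0$ embeds in the direct product of $\mathfrak S_3$ and a cyclic group. If $\omega_1=\omega_2$ on $(kc)^N$ for all $c\in Y_0/N$, then the two triples are $N$-block isomorphic.
\end{lem}

\begin{proof}
Let $c\in Y/N$ have order $n$ and let $z\in(kc)^N$. By \eqref{eq:omega}, $\omega_i(z)^n$ is a non-zero multiple of $\omega_i(z^n)$. As $z^n\in Z(kN)$, where $\omega_1=\omega_2$, the two linear forms have the same kernel on $(kc)^N$. Let $I$ be the set of those $c$ for which they are non-zero, and write $\omega_2=\nu(c)\omega_1$ on $(kc)^N$ for $c\in I$. By \eqref{eq:omega}, $I$ is a subgroup of $Y/N$ and $\nu:I\to k^\times$ is a homomorphism. Let $y\in Y$. Choosing a representative of $yN$ in $H_i$, we see that $\omega_i(yzy^{-1})=\kappa\,\omega_i(z)$, where $\kappa\in k^\times$ depends only on $\alpha$, $yN$ and $c$. Thus $I$ is normal and $\nu$ is $Y$-invariant.

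By hypothesis, $\nu$ factors through the image $I'$ of $I$ in $E:=Y/Y_0$. The group $[E,E]$ is either trivial, or has order $3$ and is inverted by an element of $E$. Being invariant, $\nu$ is therefore trivial on $I'\cap[E,E]$, and so it extends to a homomorphism $E\to k^\times$. Lift this to a linear character of $Y$ trivial on $Y_0$, and multiply $\CP_2$ by its inverse. Then (b) still holds, and now $\omega_1=\omega_2$ for every coset.

Finally, let $J$ and $\CQ$ be as in (c), with $\CQ$ realised over $\CO$. For $z\in Z(kJ)$, the element $z|_{H_i}$ acts on the reduction of $\CQ\otimes\CP_i$ as $\sum_{c\in J/N}\omega_i(z|_c)\,\overline{\CQ}(c)\otimes 1$. This scalar is the value at $z$ of the central character of $\bl(\psi_i)^J$, and it does not depend on $i$.
\end{proof}

\subsection{Finite reductive groups and automorphisms}\label{sec:aut}

In this section and the next, $\G$ may be simply connected or adjoint. The set $\Pi$ is always the one attached to the simply connected group. All Levi subgroups are assumed to be $F$-stable, and we write $K=\K^F$, $M=\M^F$, and so on. A star denotes a dual group, and $Z(\K)_{\Phi_e}$ is the maximal $\Phi_e$-torus of $Z^\circ(\K)$.

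We take the following description from \cite[Sections 1.15 and 2.5]{GLS}. The bijective endomorphisms of $\G$ generate a group $\G_{\rm ad}\rtimes(\Gamma\times\langle\phi_0\rangle)$ of abstract automorphisms. Here $\Gamma\leq\mathfrak S_3$ is the group of graph automorphisms. The map $\phi_0$ is the standard Frobenius endomorphism over $\mathbb F_p$, except in types ${\bf B}_2$ and ${\bf F}_4$ for $p=2$ and in type ${\bf G}_2$ for $p=3$, where it is a square root of it. We call the projection onto $\langle\phi_0\rangle\simeq\mathbb Z$ the \emph{degree}. The elements of degree zero are the algebraic automorphisms, and those of positive degree are Steinberg endomorphisms.

Let $\wh A$ be the centraliser of $F$ in this group. Then $A=\aut_{\mathbb F}(G):=\wh A/\langle F\rangle$ acts faithfully on $G$, and it acts on the set of $F$-stable closed subgroups of $\G$. For $Y\leq A$ we write $\wh Y$ for its preimage in $\wh A$, and $\wh Y^0$ for the elements of degree zero in $\wh Y$. The group $\wt G:=\G_{\rm ad}^F$ is normal in $A$, and $A/\wt G$ is either cyclic or the direct product of $\Gamma$ and a cyclic group. By the definition of $\Pi$,
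\begin{equation}\label{eq:out}
\text{$\wh A^0/\wt G$ is a $\Pi'$-group, and $A/\wt G$ has cyclic Sylow $r$-subgroups for $r\in\Pi$.}
\end{equation}

\subsection{$e$-Harish-Chandra theory and blocks}

The next theorem is due to Brou\'e, Malle and Michel \cite[Theorems 3.2 and 5.24]{BMM93}, and its equivariance to Cabanes and Sp\"ath \cite[Theorem 3.4]{CS13}. We use it in the form \cite[Proposition 3.1]{Ros23b}, which holds for every connected reductive group and every prime $\ell\neq p$.

\begin{theo}\label{thm:BMM}
Let $\bH$ be a Levi subgroup of $\G$. The unipotent characters of $H$ are partitioned into the series $\E(H,(\bL,\lambda))$, indexed by the $H$-classes of unipotent $e$-cuspidal pairs of $\bH$. For each such pair, with $W_H(\bL,\lambda):=N_H(\bL)_\lambda/L$, there is an $A_{\bH,\bL,\lambda}$-equivariant bijection
\[\irr(W_H(\bL,\lambda))\to\E(H,(\bL,\lambda)),\qquad\eta\mapsto\psi_\eta,\]
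such that $d(\psi_\eta)=d(\lambda)+d(\eta)$.
\end{theo}

For a Levi subgroup $\K$, let $Z_\K$ be the Sylow $\ell$-subgroup of $Z(\K)^F$. We need the following results of Cabanes and Enguehard.

\begin{theo}\label{thm:CE}
Let $\ell\in\Pi$ and let $\K$ be a Levi subgroup of $\G$.
\begin{enumerate}
\item If $\K$ is $e$-split, then $\K=C^\circ_\G(Z_\K)$ and $K=C_G(Z_\K)$.
\item If $P\neq1$ is an abelian $\ell$-subgroup of $G$, then $C^\circ_\G(P)$ is a Levi subgroup containing $P$, and $Z(C^\circ_\G(P))_{\Phi_e}\neq1$.
\item Let $\M\leq\K$ both be $e$-split, and let $\gamma\in\irr(M)$ lie in the Lusztig series of an $\ell'$-element. Then all constituents of $R_\M^\K(\gamma)$ belong to $\bl(\gamma)^K$.
\item The block of a unipotent $e$-cuspidal character of $K$ has its defect group in $Z_\K$.
\item Let $\G$ be adjoint, let $t\in\K^{*F}$ be an $\ell$-element and let $\bH\leq\K$ be dual to $C_{\K^*}(t)$. For a unipotent character $\psi$ of $H$, the block of the irreducible character $\pm R_\bH^\K(\hat t\psi)$ depends only on the $e$-Harish-Chandra series of $\psi$.
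\end{enumerate}
\end{theo}

For (i) and (ii) see \cite[Proposition 2.1]{CE94} and \cite[Propositions 13.16 and 13.19, Theorem 22.2]{CE04}. Part (iii) is \cite[Theorem 2.5]{CE99}, and (iv) and (v) are contained in \cite[Theorem 4.4]{CE94}.

\subsection{Jordan decomposition for $\Pi$-elements}\label{sec:jordan}

\emph{From here to the end of Section \ref{sec:parad}, the group $\G$ is adjoint.} All its Levi subgroups then have connected centre.

Let $\K$ be a Levi subgroup, $\T$ an $F$-stable maximal torus of $\K$, and $\theta\in\irr(T)$ a character whose order is a $\Pi$-number. It corresponds to a $\Pi$-element $t\in\K^{*F}$. The centraliser $C_{\K^*}(t)$ is connected, and it is a Levi subgroup because the primes in $\Pi$ are good \cite[Proposition 13.16]{CE04}. Since $T$ is a quotient of the cocharacter group of $\T$, we may evaluate $\theta$ on coroots. The Levi subgroup $\bH$ of $\K$ dual to $C_{\K^*}(t)$ is generated by $\T$ and the root subgroups of $\K$ with $\theta(\alpha^\vee)=1$. The character $\theta$ is the restriction of the linear character $\hat t$ of $H$, which has the same order and which we also denote by $\theta$. We call $(\bH,\theta)$ a \emph{$\Pi$-pair} of $\K$.

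The following facts are standard; see \cite[Chapter 8]{CE04}. The $K$-classes of $\Pi$-pairs correspond to the classes of $\Pi$-elements of $\K^{*F}$. The group $A_\K$ permutes the $\Pi$-pairs, and
\begin{equation}\label{eq:stab}
N_K(\bH)_\theta=H.
\end{equation}
A $\Pi$-pair can be recovered from any $F$-stable maximal torus of $\bH$. Hence a $\Pi$-pair $(\bL,\theta)$ of a Levi subgroup $\M\leq\K$ is the restriction of a unique $\Pi$-pair $(\bH,\theta)$ of $\K$, and $\bL=\bH\cap\M$. We say that $(\bH,\theta)$ is \emph{induced} by $(\bL,\theta)$.

By a theorem of Lusztig \cite[Theorem 3.3.22]{GM20}, which is valid for Steinberg endomorphisms as well, the map
\begin{equation}\label{eq:J}
J^\K_{\bH,\theta}:\psi\mapsto\pm R_\bH^\K(\theta\psi)
\end{equation}
is a bijection from the unipotent characters of $H$ onto $\E(K,t)$. It multiplies degrees by $|K:H|_{p'}$ and so preserves defects. Thus $\E_\Pi(K)$ is parametrised by the $K$-classes of triples $(\bH,\theta,\psi)$.

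By \cite[Theorem 1.3]{BDR17}, applied with an auxiliary prime not dividing $|G|$, Lusztig induction on the series of $t$ depends, up to sign, only on the intersection of the dual parabolic subgroup with $C_{\K^*}(t)$. In particular, \eqref{eq:J} does not depend on the parabolic subgroup, and the above parametrisation is $A_\K$-equivariant. Moreover, if $(\bL,\theta)$ is a $\Pi$-pair of $\M$ inducing $(\bH,\theta)$, then
\begin{equation}\label{eq:comm}
R_\M^\K\circ J^\M_{\bL,\theta}=\pm J^\K_{\bH,\theta}\circ R_\bL^\bH .
\end{equation}
Indeed, let $\bP$ and $\bQ$ be parabolic subgroups of $\K$ with Levi complements $\bH$ and $\M$ and unipotent radicals $\bP_{\rm u}$ and $\bQ_{\rm u}$. By transitivity, the two sides are inductions along $(\bP\cap\M)\bQ_{\rm u}$ and $(\bQ\cap\bH)\bP_{\rm u}$, and both groups meet $\bH$ in $\bQ\cap\bH$. On unipotent characters, $R_\bL^\bH$ is independent of the parabolic subgroup \cite[Theorem 1.33]{BMM93}.

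\section{Extendibility of characters of Levi subgroups}\label{sec:ext}

\subsection{Unipotent characters and relative Weyl groups}

Part (i) of the next proposition is essentially known \cite[Section 2.A]{Spa23}. We include it because it shares its proof with part (ii).

\begin{prop}\label{prop:unip}
Let $\bL\leq\bH$ be Levi subgroups of $\G$ and let $\lambda$ be a unipotent character of $L$.
\begin{enumerate}
\item The character $\lambda$ extends to $A_{\bL,\lambda}$.
\item Every $\eta\in\irr(N_H(\bL)_\lambda/L)$ extends to $A_{\bH,\bL,\lambda,\eta}/L$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $Z(\bH)$ is connected, $H/Z(\bH)^F=\prod_jS_j$. Here $j$ runs over the $F$-orbits of simple factors of $\bH_{\rm ad}$, and $S_j=\bS_j^{F^{m_j}}$ for a factor $\bS_j$ in the orbit $j$, whose length is $m_j$. The group $L/Z(\bH)^F$, the characters $\lambda$ and $\eta$, and the group $N_H(\bL)_\lambda/L$ decompose accordingly. An element of $A_\bH$ fixing $j$ has a representative in $\wh A$ that stabilises $\bS_j$, and this is unique up to a power of $F^{m_j}$. We obtain a homomorphism $A_{\bH,j}\to\aut_{\mathbb F}(S_j)$ extending the projection $H\to S_j$.

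Now suppose that a finite group $Y$ permutes the factors of a normal subgroup $N=\prod_jN_j$ and fixes $\vartheta=\prod_j\vartheta_j$. If each $\vartheta_j$, viewed as a character of $N$, extends to the stabiliser $Y_j$, then $\vartheta$ extends to $Y$. To see this, tensor induce to $Y$ one such extension for each orbit of indices, and multiply the results. Together with the homomorphisms above, this reduces (i) to the case $\bL=\bH=\G$ and (ii) to the case $\bH=\G$.

In both cases there is nothing to prove if $A/G$ is cyclic. Otherwise (i) is \cite[Theorem 2.4]{Mal08}. For (ii), note that $\Gamma\neq1$, so $\phi_0$ is the standard Frobenius endomorphism. Choose $g\in\G$ such that $g^{-1}\bL g$ is a standard Levi subgroup, and put $\phi:=g\phi_0g^{-1}$. As $\phi_0$ acts trivially on the Weyl group and commutes with $\Gamma$, the element $\phi$ stabilises $\bL$ and is central modulo $\bL$ in the stabiliser of $\bL$ in $\G\rtimes(\Gamma\times\langle\phi_0\rangle)$. In particular $F\phi F^{-1}\in\bL\phi$. By the Lang--Steinberg theorem, some $\phi'\in\bL\phi$ commutes with $F$. Since $\wh A\cap\bL=L$, the image of $\phi'$ in $A_\bL/L$ is central.

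The element $\phi'$ acts trivially on the Dynkin diagram of $\bL$. On each factor of $L/Z(\bL)^F$ it therefore induces the product of an inner-diagonal and a field automorphism, and so it fixes $\lambda$ by \cite[Theorem 2.5]{Mal08}. As $\phi'$ has degree one, the group $E:=A_{\bL,\lambda,\eta}/L$ is generated by the central element $\phi'$ and the subgroup $E^0$ coming from elements of degree zero. The quotient of $E^0$ by $N_G(\bL)_\lambda/L$ embeds in $\Gamma$, so its Sylow subgroups are cyclic. Hence $\eta$ extends to $E^0$ by \cite[Corollaries 11.22 and 11.31]{Isa76}, and then to $E=E^0Z(E)$.
\end{proof}

\subsection{Characters in the series of $\Pi$-elements}

We first find a parabolic subgroup that is stable under the relevant algebraic automorphisms. It need not be stable under $F$.

\begin{lem}\label{lem:parabolic}
Let $(\bH,\theta)$ be a $\Pi$-pair of $\G$ and put $Y:=A_{\bH,\theta}$. Then $\theta$ extends to $Y$, and $\bH$ is a Levi complement of a $\wh Y^0$-stable parabolic subgroup of $\G$.
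\end{lem}

\begin{proof}
By \eqref{eq:stab}, $Y/H$ embeds in $A/G$. By \eqref{eq:out}, its Sylow $r$-subgroups are cyclic for each prime $r$ dividing the order of the linear character $\theta$. Hence $\theta$ extends to $Y$ by \cite[Theorem 6.26]{Isa76}.

Choose an $F$-stable Borel subgroup of $\bH$ and an $F$-stable maximal torus $\T$ in it. Let $Y'$ be their common stabiliser in $\wh Y^0$. Then $\wh Y^0=HY'$, and $Q:=Y'/T\simeq\wh Y^0/H$ is a $\Pi'$-group by \eqref{eq:stab} and \eqref{eq:out}. It acts on the cocharacter group of $\T$ and fixes $\theta$. Let $\Psi\subseteq\Phi$ be the sets of coroots of $\bH$ and $\G$. For $\beta\in\Phi\setminus\Psi$ put $v_\beta:=\sum_{x\in Q}x(\beta)$. Then
\[\theta(v_\beta)=\theta(\beta)^{|Q|}\neq1.\]
As $\bH$ is a Levi subgroup, $\mathbb Z\Phi\cap\mathbb Q\Psi=\mathbb Z\Psi$, and $\theta$ is trivial on this group. Therefore $v_\beta\notin\mathbb Q\Psi$. Choose a linear form $f$ on $\mathbb Q\Phi$ that vanishes on $\Psi$ and on no $v_\beta$. The form $f':=\sum_{x\in Q}f\circ x$ is $Q$-invariant, and the coroots on which it vanishes are exactly those in $\Psi$. The roots $\alpha$ with $f'(\alpha^\vee)\geq0$ define a parabolic subgroup with Levi complement $\bH$, which is stable under $Y'$ and $H$.
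\end{proof}

\begin{theo}\label{thm:ext}
If $\K$ is a Levi subgroup of the adjoint group $\G$, then every $\chi\in\E_\Pi(K)$ extends to $A_{\K,\chi}$.
\end{theo}

\begin{proof}
Let $(\bH,\theta)$ be a $\Pi$-pair of $\K$ corresponding to $t$. We prove the statement for all characters in $\E(K,t)$. Put $Y:=A_{\K,\bH,\theta}$, so that $Y\cap K=H$ and the stabiliser of $\E(K,t)$ in $A_\K$ is $KY$. The group $Y$ stabilises the $\Pi$-pair of $\G$ induced by $(\bH,\theta)$. We apply Lemma \ref{lem:parabolic} to that pair and intersect with $\K$. This shows that $\theta$ extends to $Y$, and that $\bH$ is a Levi complement of a $\wh Y^0$-stable parabolic subgroup $\bP$ of $\K$. By Proposition \ref{prop:unip}(i), for each unipotent character $\psi$ of $H$ the character $\theta\psi$ extends to $Y_\psi$.

\emph{Step 1: restriction of scalars.} Let $\phi\in\wh Y$ have minimal positive degree, and write $F=y_0\phi^r$ with $y_0\in\wh Y^0$ and $r\geq 1$. Then $y_0$ commutes with $\phi$. For a $\wh Y^0$-stable closed subgroup $\bS$ of $\K$, let $\ul\bS$ be the group of maps $a:\wh Y\to\bS$ such that
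\[a(Fw)=a(w)\quad\text{and}\quad a(yw)=y(a(w))\qquad(w\in\wh Y,\ y\in\wh Y^0).\]
Evaluation at $1,\phi,\dots,\phi^{r-1}$ identifies $\ul\bS$ with the algebraic group $\bS^r$. Thus $\ul\bP$ is a parabolic subgroup of $\ul\K$ with Levi complement $\ul\bH$ and unipotent radical $\ul{\bP_{\rm u}}$. Define $(\ul Fa)(w):=\phi(a(\phi^{-1}w))$, which in coordinates reads
\[\ul F(a_0,\dots,a_{r-1})=\bigl(y_0\phi(a_{r-1}),\phi(a_0),\dots,\phi(a_{r-2})\bigr).\]
Since $\ul F^r$ acts as $F$ on each factor, $\ul F$ is a Steinberg endomorphism of $\ul\K$, and it stabilises $\ul\bH$. Its fixed points are the maps $a_g:w\mapsto w(g)$ with $g\in K$. In this way we identify $\ul\K^{\ul F}$ with $K$ and $\ul\bH^{\ul F}$ with $H$.

The $\ul F$-stable maximal tori of $\ul\K$ are the products $\prod_i\phi^i(\T)$, where $\T$ is an $F$-stable maximal torus of $\K$. For a Borel subgroup of the form $\prod_i\phi^i(\mathbf B)$, the first projection is a bijective equivariant morphism between the Deligne--Lusztig varieties. So $(\ul\K,\ul F)$ and $(\K,F)$ have the same Deligne--Lusztig characters and the same Lusztig series, and likewise for $\bH$ (compare \cite{Dig99}). The coroots of $\ul\K$ killed by $\theta$ are those of $\ul\bH$. Lusztig's theorem, applied to $(\ul\K,\ul F)$, now shows that
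\[\psi\mapsto\chi_\psi:=\pm R_{\ul\bH\leq\ul\bP}^{\ul\K}(\theta\psi)\]
is a bijection from the unipotent characters of $H$ onto $\E(K,t)$.

\emph{Step 2: the action on cohomology.} Let $\wh Y$ act on $\ul\K$ by $(y\cdot a)(w):=a(wy)$. This action factors through $Y$. Each element permutes the coordinates and applies elements of $\wh Y^0$ to them, so it is an algebraic automorphism that stabilises $\ul\bH$, $\ul\bP$ and $\ul{\bP_{\rm u}}$. It commutes with $\ul F$ and sends $a_g$ to $a_{y(g)}$. An element $h\in H$ acts as conjugation by $a_h$. Hence $K\rtimes Y$ acts on the variety
\[\mathcal V:=\{a\in\ul\K\mid a^{-1}\ul F(a)\in\ul{\bP_{\rm u}}\}\]
by $(g,y)a:=a_g\,(y\cdot a)$. The kernel of the multiplication map $K\rtimes Y\to KY$ is $\Delta:=\{(h^{-1},h)\mid h\in H\}$, and $(h^{-1},h)$ acts on $\mathcal V$ as right multiplication by $a_h^{-1}$. These are the actions of $K$ and $H$ that define $R_{\ul\bH\leq\ul\bP}^{\ul\K}$. It follows that $\psi\mapsto\chi_\psi$ is $Y$-equivariant, and therefore $A_{\K,\chi_\psi}=KY_\psi$.

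Let $V$ be a $Y_\psi$-module affording an extension of $\theta\psi$, and view it as a module for $K\rtimes Y_\psi$. The $\Delta$-coinvariants
\[\sum_i(-1)^i\bigl(H^i_c(\mathcal V)\otimes V\bigr)_\Delta\]
afford a virtual character of $KY_\psi$ whose restriction to $K$ is $\pm\chi_\psi$. So the multiplicities of $\chi_\psi$ in the members of $\irr(KY_\psi\mid\chi_\psi)$ have greatest common divisor $1$. Each multiplicity is the degree of a projective representation of $KY_\psi/K$ whose factor set represents the inverse of the cohomology class attached to $\chi_\psi$. Taking determinants, we see that it annihilates that class. The class is thus trivial, and $\chi_\psi$ extends to $KY_\psi$ by \cite[Theorem 11.7]{Isa76}.
\end{proof}

\section{Parametrisation of $e$-Harish-Chandra series}\label{sec:par}

\subsection{The adjoint group}\label{sec:parad}

\begin{defin}\label{def:cusp}
A \emph{cuspidal pair} is a pair $(\M,\mu)$ with $\mu=J^\M_{\bL,\theta}(\lambda)$, where $(\bL,\theta)$ is a $\Pi$-pair of the Levi subgroup $\M$, the character $\lambda$ of $L$ is unipotent and $e$-cuspidal, and $\M=C_\G(Z(\bL)_{\Phi_e})$. For an $e$-split Levi subgroup $\K\geq\M$, we denote by $\E(K,(\M,\mu))$ the set of constituents of $R_\M^\K(\mu)$.
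\end{defin}

The case $\theta=1$ gives the unipotent $e$-cuspidal pairs. In general, let $(\bH,\theta)$ be the $\Pi$-pair of $\K$ induced by $(\bL,\theta)$. Then $\bL=\bH\cap\M$ is $e$-split in $\bH$, and \eqref{eq:comm} gives
\begin{equation}\label{eq:series}
\E(K,(\M,\mu))=J^\K_{\bH,\theta}\bigl(\E(H,(\bL,\lambda))\bigr).
\end{equation}
For statements close to part (i) below, see \cite[Theorem A]{Ros24} and \cite[Section 2.2]{KM23}.

\begin{prop}\label{prop:par}
Let $\K$ be an $e$-split Levi subgroup of $\G$.
\begin{enumerate}
\item The set $\E_\Pi(K)$ is partitioned into the series $\E(K,(\M,\mu))$, indexed by the $K$-classes of cuspidal pairs with $\M\leq\K$.
\item For each such pair there is a defect preserving $A_{\K,\M,\mu}$-equivariant bijection
\[\Omega:\E(K,(\M,\mu))\to\irr(N_K(\M)\mid\mu).\]
\item Each $\chi\in\E(K,(\M,\mu))$ extends to $A_{\K,\chi}$, and $\Omega(\chi)$ extends to $A_{\K,\M,\Omega(\chi)}$.
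\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi=J^\K_{\bH,\theta}(\psi)$, and let $\psi\in\E(H,(\bL,\lambda))$ for a unipotent $e$-cuspidal pair $(\bL,\lambda)$ of $\bH$. The group $\M:=C_\G(Z(\bL)_{\Phi_e})$ lies in $\K$ because $Z(\K)_{\Phi_e}\leq Z(\bL)_{\Phi_e}$, and $\M\cap\bH=\bL$. So $(\bL,\theta)$ is a $\Pi$-pair of $\M$, and by \eqref{eq:series} the character $\chi$ lies in the series of $(\M,J^\M_{\bL,\theta}(\lambda))$. Moreover, $\chi$ determines $(\bH,\theta,\psi)$ up to $K$-conjugacy and $\psi$ determines $(\bL,\lambda)$ up to $H$-conjugacy. This proves (i).

Fix $(\M,\mu)$ with $\bL$, $\theta$, $\lambda$ and $\bH$ as above, and let $Y$ be the stabiliser of $(\K,\bL,\theta|_L,\lambda)$ in $A$. It stabilises $\M$ and $(\bH,\theta)$. Since $\mu$ determines $(\bL,\theta|_L,\lambda)$ up to $M$-conjugacy, we have $A_{\K,\M,\mu}=MY$. By \eqref{eq:stab}, $Y\cap M=L$ and $Y\cap K=N_H(\bL)_\lambda$. We may therefore identify
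\[A_{\K,\M,\mu}/M=Y/L\leq A_{\bH,\bL,\lambda}/L\qquad\text{and}\qquad N_K(\M)_\mu/M=W_H(\bL,\lambda).\]
By Theorem \ref{thm:ext}, $\mu$ has an extension $\wh\mu$ to $A_{\K,\M,\mu}$. With the notation of Theorem \ref{thm:BMM}, define
\[\Omega\bigl(J^\K_{\bH,\theta}(\psi_\eta)\bigr):=\bigl(\wh\mu|_{N_K(\M)_\mu}\,\eta\bigr)^{N_K(\M)}\qquad(\eta\in\irr(W_H(\bL,\lambda))).\]
This is a bijection by \eqref{eq:series}, Gallagher's theorem and the Clifford correspondence. It is $Y$-equivariant by construction, and $M$ acts trivially on both sides. The two characters have defects $d(\lambda)+d(\eta)$ and $d(\mu)+d(\eta)$, and these are equal. This proves (ii).

The first claim in (iii) is Theorem \ref{thm:ext}. By Proposition \ref{prop:unip}(ii), $\eta$ has an extension $\wh\eta$ to $A_{\K,\M,\mu,\eta}/M$. The stabiliser of $\Omega(\chi)$ in $A_{\K,\M}$ is $N_K(\M)A_{\K,\M,\mu,\eta}$, and inducing $\wh\mu\wh\eta$ to this group gives an extension of $\Omega(\chi)$.
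\end{proof}

\begin{lem}\label{lem:blocks}
Let $\ell\in\Pi$ and let $(\M,\mu)$ be a cuspidal pair.
\begin{enumerate}
\item If $\K\geq\M$ is $e$-split and $\chi\in\E(K,(\M,\mu))$, then $\bl(\mu)^K=\bl(\chi)$.
\item If $\M=\G$, then $\mu$ has defect zero.
\end{enumerate}
\end{lem}

\begin{proof}
Keep the notation of \eqref{eq:series}, and write $\theta=\theta_\ell\theta_{\ell'}$. Let $(\K_1,\theta_{\ell'})$ be the $\Pi$-pair of $\K$ determined by $\theta_{\ell'}$. Then $(\bH,\theta_\ell)$ is a $\Pi$-pair of $\K_1$, and
\[J^\K_{\bH,\theta}(\psi)=\pm R_{\K_1}^\K\bigl(\theta_{\ell'}\,J^{\K_1}_{\bH,\theta_\ell}(\psi)\bigr).\]
As $\psi$ runs over $\E(H,(\bL,\lambda))$, the characters $J^{\K_1}_{\bH,\theta_\ell}(\psi)$ lie in a single unipotent block by Theorem \ref{thm:CE}(v). On the unipotent blocks of $K_1$, the map $\pm R_{\K_1}^\K(\theta_{\ell'}\,\cdot\,)$ is induced by a Morita equivalence \cite[Th\'eor\`eme B$'$]{BR03}. Hence $\E(K,(\M,\mu))$ is contained in a single block $b$.

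Let $d^1$ denote multiplication by the characteristic function of the set of $\ell$-regular elements. It commutes with Lusztig induction and with the projections onto blocks. We have $d^1\mu=\pm d^1R_\bL^\M(\theta_{\ell'}\lambda)$. So $d^1\mu$ is a combination of functions $d^1\gamma$, where $\gamma$ lies in $\bl(\mu)$ and in the series of an $\ell'$-element. By Theorem \ref{thm:CE}(iii), the class function $d^1R_\M^\K(\mu)$ belongs to $\bl(\mu)^K$. It also belongs to $b$, and its value at the identity is not zero. This proves (i).

If $\M=\G$, then $Z(\bL)_{\Phi_e}=1$. Since $Z(C^\circ_\G(Z_\bL))\leq Z(\bL)$, Theorem \ref{thm:CE}(ii) forces $Z_\bL=1$. Now $d(\mu)=d(\lambda)=0$ by Theorem \ref{thm:CE}(iv).
\end{proof}

\subsection{The simply connected group}\label{sec:sc}

\emph{From now on $\G$ is simply connected again.} Let $\pi:X\to A$ be given by the conjugation action on $G$, so that $\ker\pi=C_X(G)$. We let $X$ act on Levi subgroups through $\pi$. The Levi subgroups of $\G$ and $\G_{\rm ad}$ correspond bijectively, and we write $\wt K\leq\wt G$ for the group of $F$-fixed points of the image of $\K$. For $\M\leq\K$ we have $\wt K=\pi(K)\wt M$ and $\pi(K)\cap\wt M=\pi(M)$. The group $\wt K/\pi(K)$ is abelian of order $|Z(G)|$, which is a $\Pi'$-number.

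The map $\wt\chi\mapsto\wt\chi\circ\pi$ is an $A$-equivariant bijection $\E_\Pi(\wt K)\to\E_\Pi(K)$. Indeed, multiplication by a non-trivial character of $\wt K/\pi(K)$ takes each member of $\E_\Pi(\wt K)$ out of this set. So the pull-backs are irreducible and distinct. They make up $\E_\Pi(K)$ because Lusztig induction commutes with pull-back \cite[Proposition 3.3.24]{GM20}, and because the characters of $\Pi$-order of $T$ and $\wt T$ correspond for each $F$-stable maximal torus $\T$. We define the cuspidal pairs of $\G$, and their series, by pulling back those of $\G_{\rm ad}$. The series of $(\M,\mu)$ in $K$ is again the set of constituents of $R_\M^\K(\mu)$.

As $\wt K=\pi(K)\wt M$, two cuspidal pairs are $K$-conjugate if and only if they are $\wt K$-conjugate, and $N_K(\M)_\mu/M\simeq N_{\wt K}(\M)_{\wt\mu}/\wt M$. By Gallagher's theorem, pull-back is therefore also a bijection $\irr(N_{\wt K}(\M)\mid\wt\mu)\to\irr(N_K(\M)\mid\mu)$. Both bijections preserve defects, because $|K|=|\wt K|$ and $|M|=|\wt M|$. Thus Proposition \ref{prop:par}(i)--(ii) and Lemma \ref{lem:blocks}(ii) hold for $\G$.

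Let $\chi\in\E(K,(\M,\mu))$ and $\psi:=\Omega(\chi)$. Pulling back the extensions of Proposition \ref{prop:par}(iii) along $\pi$, we obtain
\begin{equation}\label{eq:hats}
\text{extensions $\wh\chi\in\irr(X_{\K,\chi})$ of $\chi$ and $\wh\psi\in\irr(X_{\K,\M,\psi})$ of $\psi$, trivial on $C_X(G)$.}
\end{equation}
We choose $\Omega$, $\wh\chi$ and $\wh\psi$ for representatives of the orbits of $(\K,\M,\mu)$, $(\K,\chi)$ and $(\K,\M,\psi)$ respectively, and transport them by conjugation. They then depend $X$-equivariantly on these data. The groups in \eqref{eq:hats} contain $\pi^{-1}(\wt K)$ and $\pi^{-1}(\wt M)$ respectively.

\begin{lem}\label{lem:cong}
Let $\ell\in\Pi$ and $x\in\pi^{-1}(\wt M)$, and let $z$ be a $K$-invariant $\CO$-linear combination of elements of $Kx$. Then $z$ acts by a scalar in a representation affording $\wh\chi$. This scalar has the same reduction as some eigenvalue of $z|_{Mx}$ in a representation affording $\wh\psi$.
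\end{lem}

\begin{proof}
The element $y:=\pi(z)$ of $\CO\wt K$ is $\pi(K)$-invariant, and $y|_{\wt M}=\pi(z|_{Mx})$. As $\chi$ and $\mu$ are irreducible, $y$ and $y|_{\wt M}$ act by scalars in representations affording $\wt\chi$ and $\wt\mu$. The second scalar is an eigenvalue of $z|_{Mx}$ for $\wh\psi$, since $\wt\psi$ lies above $\wt\mu$. Neither scalar changes if we replace $y$ by the average of its conjugates under the $\ell'$-group $\wt M/\pi(M)$. Then $y$ is central in $\CO\wt K$, and the two scalars have the same reduction because $\bl(\wt\mu)^{\wt K}=\bl(\wt\chi)$ by Lemma \ref{lem:blocks}(i).
\end{proof}

\section{Towards the main theorems}\label{sec:final}

\subsection{Characters of $e$-chain stabilisers}\label{sec:echains}

Let $\sigma=\{\bL_i\}$ be an $e$-chain and put $\K:=\bL(\sigma)$, so that $K\unlhd X_\sigma$. If $\M<\K$ is $e$-split, we write $\sigma+\M$ for the chain obtained by appending $\M$. Suppose that $\ell\in\Pi$. Since $Z_{\bL_i}\leq Z_\K$ for all $i$, Theorem \ref{thm:CE}(i) gives
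\begin{equation}\label{eq:cent}
C_G(Z_\K)=K\qquad\text{and}\qquad C_X(Z_\K)\leq X_\sigma.
\end{equation}
Let $\vartheta\in\irr(G_\sigma)$ lie above $\chi\in\irr(K)$. By \eqref{eq:cent} and \cite[Theorem 4.14]{Nav98}, the block $\bl(\vartheta)^G$ is defined, and its central character at $z\in Z(kG)$ is that of $\vartheta$ at $z|_K$. This agrees with the central character of $\chi$ at $z|_K$, so
\begin{equation}\label{eq:ind}
\bl(\vartheta)^G=\bl(\chi)^G.
\end{equation}

Now let $\ell\neq p$ be arbitrary. We treat two cases simultaneously. In each, we specify a class of cuspidal pairs and, for every $e$-split $\K$, a set of linear characters $\zeta$ of $K$ which we call \emph{twists}.
\begin{description}
\item[Case 1.] All cuspidal pairs are allowed, and the only twist is $\zeta=1$.
\item[Case 2.] Only unipotent cuspidal pairs are allowed, and the twists are the characters of $K/[\K,\K]^F$.
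\end{description}
In Case 2 the twists are the characters $\hat z$ with $z\in Z(\K^*)^F$, and $\chi\hat z\in\E(K,z)$ when $\chi$ is unipotent \cite[(8.19) and Proposition 8.26]{CE04}. So in both cases, if $\chi$ lies in the series of an allowed pair, then $\chi\zeta$ determines $\chi$ and $\zeta$. Also, a twist is determined by its restriction to $M$, since $K=[\K,\K]^FM$.

Fix one of the cases. Let $\sigma$ run over the $e$-chains, $(\M,\mu)$ over the allowed pairs with $\M<\K:=\bL(\sigma)$, and $\zeta$ over the twists of $K$. We define two sets.
\begin{itemize}
\item $\D_1$ consists of the pairs $(\sigma,\vartheta)$ where $\vartheta\in\irr(G_\sigma)$ lies above $\chi\zeta$ for some $\chi\in\E(K,(\M,\mu))$.
\item $\D_2$ consists of the pairs $(\sigma+\M,\vartheta)$ where $\vartheta\in\irr(G_{\sigma+\M})$ lies above $\mu\,\zeta|_M$.
\end{itemize}
By Clifford's theorem and Proposition \ref{prop:par}(i), these sets are disjoint, and each of their members determines $(\M,\mu)$ up to conjugacy under the chain stabiliser. We call the $G$-class of $(\M,\mu)$ its \emph{support}.

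For $\ell\in\Pi$, the set $\CL^d_{\rm u}(B)_\pm$ is the intersection of $\CL^d(B)_\pm$ with the set $\D_1\cup\D_2$ of Case 2. In \cite{Ros23b} the pair $(\M,\mu)$ is recorded as well. By the previous paragraph, this does not change the set of $G$-orbits.

\begin{prop}\label{prop:chains}
In either case there is an $A$-equivariant bijection $\D_1/G\to\D_2/G$ with the following properties. If it sends the orbit of $(\sigma,\vartheta_1)$ to that of $(\rho,\vartheta_2)$, then $|\rho|=|\sigma|+1$, $d(\vartheta_1)=d(\vartheta_2)$, and the two pairs have the same support. If moreover $\ell\in\Pi$, then
\[(X_{\sigma,\vartheta_1},G_\sigma,\vartheta_1)\sim_G(X_{\rho,\vartheta_2},G_\rho,\vartheta_2),\]
and in particular $\bl(\vartheta_1)^G=\bl(\vartheta_2)^G$.
\end{prop}

\begin{proof}
\emph{Step 1: the bijection.} Take $\sigma$, $\K$, $(\M,\mu)$, $\zeta$ and $\chi$ as in the definition of $\D_1$. Put $\rho:=\sigma+\M$, $\psi:=\Omega(\chi)$ and
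\[U:=X_{\sigma,\chi,\zeta},\qquad V:=X_{\rho,\psi,\zeta},\qquad U_0:=U\cap G,\qquad V_0:=V\cap G.\]
Then $U$ is the stabiliser of $\chi\zeta$ in $X_\sigma$. Likewise $V$ is the stabiliser in $X_\rho$ of the character $\psi\zeta$ of $N_K(\M)\unlhd X_\rho$, because $\psi\zeta$ determines $\zeta|_M$ and hence $\zeta$ and $\psi$. By the equivariance of $\Omega$, the characters $\chi$ and $\psi$ have the same stabiliser $S$ in $X_{\sigma,\M,\mu,\zeta}$. Proposition \ref{prop:par}(i) gives $U=KS$, and Clifford's theorem gives $V=N_K(\M)S$. Hence
\[U=KV\qquad\text{and}\qquad K\cap V=N_K(\M).\]
As $\zeta$ is linear and $U$-invariant, restriction is a bijection from $\irr(U_0\mid\zeta)$ onto the set of irreducible characters of $V_0$ above $\zeta|_{N_K(\M)}$. For $\xi\in\irr(U_0\mid\zeta)$, use \eqref{eq:hats} to define
\[\vartheta_1:=\bigl(\wh\chi|_{U_0}\,\xi\bigr)^{G_\sigma}\qquad\text{and}\qquad\vartheta_2:=\bigl(\wh\psi|_{V_0}\,\xi|_{V_0}\bigr)^{G_\rho}.\]
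By \cite[Theorems 6.11 and 6.16]{Isa76}, the maps $\xi\mapsto\vartheta_1$ and $\xi\mapsto\vartheta_2$ are bijections onto $\irr(G_\sigma\mid\chi\zeta)$ and $\irr(G_\rho\mid\psi\zeta)$. The two characters have the same defect, since $d(\chi)=d(\psi)$ and $|U_0:K|=|V_0:N_K(\M)|$.

We now have two $X$-equivariant maps on the set of tuples $(\sigma,\M,\mu,\chi,\zeta,\xi)$, with values $(\sigma,\vartheta_1)$ and $(\rho,\vartheta_2)$. They are onto $\D_1$ and $\D_2$ respectively. Given $(\sigma,\vartheta_1)$, the triple $(\chi,\zeta,\xi)$ is determined up to $G_\sigma$-conjugacy. Then $(\M,\mu)$ is determined up to conjugacy under $K$, which fixes the other entries. Given $(\rho,\vartheta_2)$, we recover $\sigma$ and $\M$, and $(\psi,\zeta,\xi)$ is determined up to $G_\rho$-conjugacy. Then $\mu$ is determined up to conjugacy under $N_K(\M)$, and $\chi=\Omega^{-1}(\psi)$. So both maps induce bijections on $G$-orbits, and we obtain the bijection $\D_1/G\to\D_2/G$.

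\emph{Step 2: projective representations.} The stabilisers of the two pairs are
\[H_1:=X_{\sigma,\vartheta_1}=G_\sigma U_\xi\qquad\text{and}\qquad H_2:=X_{\rho,\vartheta_2}=G_\rho V_\xi,\]
and $U_\xi=KV_\xi$. Put $Y:=GH_1=GH_2$, so that $Y_\sigma=H_1$ and $Y_\rho=H_2$. Let $\CQ$ be a projective representation of $U_\xi$ associated with $\xi$, whose factor set $\alpha$ takes its values in roots of unity. We view $\alpha$ as a factor set of $Y/G\simeq U_\xi/U_0$. Let $\mathcal R_1$ and $\mathcal R_2$ be representations affording $\wh\chi$ and $\wh\psi$. In the central extension of $Y$ defined by $\alpha$, we can induce $\mathcal R_1\otimes\CQ$ from $U_\xi$ to $H_1$, and $\mathcal R_2\otimes\CQ$ from $V_\xi$ to $H_2$. This gives projective representations $\CP_i$ associated with $\vartheta_i$, both with factor set $\alpha$. Each $\CP_i$ contains $\mathcal R_i\otimes\CQ$ as a direct summand of its restriction to $U_\xi$ or $V_\xi$. An element $x\in C_X(G)$ lies in $V_\xi$ and acts trivially in $\mathcal R_i$. So the scalar matrices $\CP_1(x)$ and $\CP_2(x)$ both have the same scalar as $\CQ(x)$. Thus condition (b) of Section \ref{sec:triples} holds.

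\emph{Step 3: blocks.} Assume that $\ell\in\Pi$. By \eqref{eq:cent}, condition \eqref{eq:Z} holds with $Z_1:=Z_\K$ and $Z_2:=Z_\M$. We apply Lemma \ref{lem:block} with $N:=G$ and $Y_0:=Y\cap\pi^{-1}(\wt G)$. The group $Y/Y_0$ embeds in $A/\wt G$ and so has the required form. It remains to show that $\omega_1(z)=\omega_2(z)$ for every $G$-class sum $z$ in a coset $c\in Y_0/G$.

Write $c=Gx$ with $\pi(x)\in\wt M$. Then $x$ stabilises $\rho$, centralises $Z_\M$ and fixes $\chi$, $\psi$ and $\zeta$. Hence $x\in V\cap H_2=V_\xi$. By \eqref{eq:cent} we have $c\cap C_Y(Z_\K)=Kx$ and $c\cap C_Y(Z_\M)=Mx$. The elements $z|_{Kx}$ and $z|_{Mx}$ are invariant under $G_\sigma$ and $G_\rho$ respectively, so they act in $\CP_1$ and $\CP_2$ by scalars $s_1$ and $s_2$. By \eqref{eq:omega}, $\overline{s_i}=\omega_i(z)$.

Write $z|_{Kx}=\sum_{g\in K}n_g\,gx$ and put $z':=\sum_{g\in K}n_g\zeta(g)\,gx$. As $x$ fixes $\zeta$, the element $z'$ is again $K$-invariant. Since $\CQ(gx)=\zeta(g)\CQ(x)$ for $g\in K$, restricting to the summands $\mathcal R_i\otimes\CQ$ gives
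\[s_1\cdot1=\mathcal R_1(z')\otimes\CQ(x)\qquad\text{and}\qquad s_2\cdot1=\mathcal R_2(z'|_{Mx})\otimes\CQ(x).\]
Fix an eigenvalue $\varepsilon$ of $\CQ(x)$, which is a root of unity. Then $\mathcal R_1(z')$ is the scalar $s_1/\varepsilon$, and every eigenvalue of $\mathcal R_2(z'|_{Mx})$ equals $s_2/\varepsilon$. Lemma \ref{lem:cong} now gives $\overline{s_1}=\overline{s_2}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:C} and \ref{thm:D}}

The bijection of Proposition \ref{prop:chains} and its inverse together form an $A$-equivariant involution $\iota$ of $(\D_1\cup\D_2)/G$. It changes the parity of the length and preserves defects and supports. If $\ell\in\Pi$, it also preserves induced blocks and gives $G$-block isomorphic triples.

\begin{proof}[Proof of Theorem \ref{thm:C}]
In Case 2, $\iota$ restricts to the bijection $\CL^d_{\rm u}(B)_+/G\to\CL^d_{\rm u}(B)_-/G$ required in (i). For (ii), work in Case 1. As $\bL\neq\G$, the number $k^d(\sigma;\bL,\lambda)$ counts the $G$-orbits in $\D_1\cup\D_2$ with defect $d$ and support $(\bL,\lambda)$ whose chain is conjugate to $\sigma$. The involution $\iota$ shows that $\sum_\sigma(-1)^{|\sigma|}k^d(\sigma;\bL,\lambda)=0$, where $\sigma$ runs over all $e$-chains up to conjugacy. The term of the chain $\{\G\}$ is the number of characters of defect $d$ in $\E(G,(\bL,\lambda))$.
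\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The bijection and the extensions were obtained in Section \ref{sec:sc}. If $\M=\G$, the two triples coincide. Otherwise, take $\sigma=\{\G\}$ in Case 1 of the proof of Proposition \ref{prop:chains}. Then $\xi=1$, $\vartheta_1=\chi$ and $\vartheta_2=\Omega(\chi)$, so that proposition gives the $G$-block isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Let $\CN_\pm$ and $\CL_\pm$ be the sets of normal $\ell$-chains and of $e$-chains $\sigma$ with $(-1)^{|\sigma|}=\pm1$. The next lemma rests on the homotopy equivalence of \cite[Theorem A]{Ros23a}, which we need to be equivariant under automorphisms. Combining it with Burnside's theorem on marks allows us to bypass the cancellation theorems of that paper.

\begin{lem}\label{lem:homotopy}
If $\ell\in\Pi$, there is an $A$-equivariant bijection $\beta:\CN_+\sqcup\CL_-\to\CN_-\sqcup\CL_+$.
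\end{lem}

\begin{proof}
Two finite $A$-sets are isomorphic if every subgroup of $A$ has the same number of fixed points on both. So it suffices to show that $|\CN_+^E|-|\CN_-^E|=|\CL_+^E|-|\CL_-^E|$ for all $E\leq A$.

Following \cite[Proposition 3.3]{KR89}, consider a normal chain whose last term $P_n$ has derived subgroup $D\neq1$, and let $j$ be minimal with $D\leq P_j$. Insert $P_{j-1}D$ if it is properly contained in $P_j$, and delete $P_j$ otherwise. The last term is never deleted, because $D$ lies in the Frattini subgroup of $P_n$. This defines an equivariant involution that changes parity. We may therefore restrict attention to chains of abelian subgroups.

Let $\mathcal A$ be the poset of non-trivial abelian $\ell$-subgroups of $G$, and let $\mathcal M$ be the poset of proper $e$-split Levi subgroups under reverse inclusion. By Theorem \ref{thm:CE}(i)--(ii), the formulae
\[f(P):=C_\G\bigl(Z(C^\circ_\G(P))_{\Phi_e}\bigr),\qquad g(\K):=Z_\K,\qquad h(P):=Z_{C^\circ_\G(P)}\]
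define $A$-equivariant poset maps $f:\mathcal A\to\mathcal M$, $g:\mathcal M\to\mathcal A$ and $h:\mathcal A\to\mathcal A$. They satisfy $fg={\rm id}$ and $gf(P)\leq h(P)\geq P$. By \cite[1.3]{Qui78}, $f$ and $g$ restrict to inverse homotopy equivalences between $\mathcal A^E$ and $\mathcal M^E$. These posets thus have the same Euler characteristic, which is the required equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We begin with $e$-chains. Let $(\sigma,\vartheta)\in\CL^d(B)_\pm$, put $\K:=\bL(\sigma)$, and let $\chi\in\irr(K)$ lie below $\vartheta$. By \eqref{eq:ind}, $\bl(\chi)^G=B$. Let $s$ be the $\ell'$-part of the semisimple label of $\chi$. The block $\bl(\chi)$ contains some $\gamma\in\E(K,s)$ by \cite[Theorem 9.12]{CE04}. The constituents of $R_\K^\G(\gamma)\neq0$ lie in $\E(G,s)$, and they lie in $B$ by Theorem \ref{thm:CE}(iii). So $s$ is a $\Pi$-element and $\chi\in\E_\Pi(K)$. Let $(\M,\mu)$ be a cuspidal pair with $\chi\in\E(K,(\M,\mu))$. If $\M=\G$, then $\vartheta=\mu$ has defect zero by Lemma \ref{lem:blocks}(ii), contrary to the assumption on $B$. Therefore $(\sigma,\vartheta)$ belongs to the set $\D_1\cup\D_2$ of Case 1. It follows that $\iota$ restricts to a bijection
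\[\Lambda_e:\CL^d(B)_+/G\to\CL^d(B)_-/G\]
with all the stated properties.

Next, let $\beta$ be as in Lemma \ref{lem:homotopy}. The chains $\sigma$ and $\beta(\sigma)$ have the same stabiliser in $X$, and hence in $G$. So $(\sigma,\vartheta)\mapsto(\beta(\sigma),\vartheta)$ induces an $A_B$-equivariant bijection
\[\beta_*:\bigl(\C^d(B)_+\sqcup\CL^d(B)_-\bigr)/G\to\bigl(\C^d(B)_-\sqcup\CL^d(B)_+\bigr)/G\]
that leaves the triple $(X_{\sigma,\vartheta},G_\sigma,\vartheta)$ unchanged. Given an orbit in $\C^d(B)_+/G$, apply $\beta_*$, and then apply $\beta_*\Lambda_e$ for as long as the result lies in $\CL^d(B)_+/G$. No orbit is visited twice, since $\beta_*$ and $\Lambda_e$ are injective. The process therefore ends in $\C^d(B)_-/G$, and it can be reversed. This defines an $A_B$-equivariant bijection $\Lambda$.

Each step either keeps the triple or replaces it by a $G$-block isomorphic one, and $\sim_G$ is transitive. If $\Lambda_e$ is never applied, we need the initial triple to be related to itself. This holds because the last term of a normal $\ell$-chain lies in every defect group of the chain stabiliser, and its centraliser in $X$ stabilises the chain.
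\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Each of these groups is $\G^F$ for a simple, simply connected group $\G$ of classical type with $Z(G)=1$, and none has type ${\bf D}_4(q)$ or ${}^3{\bf D}_4(q)$. So $\Pi$ is the set of all odd primes. As $p=2$, every semisimple element of the dual group is a $\Pi$-element. Thus every block is a $\Pi$-block, and Theorem \ref{thm:A} applies.
\end{proof}

\end{document}
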